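\documentclass[preprint,nopreprintnumbers,titlepage,amsmath,amssymb,aps,pra]{revtex4-2}

\usepackage{bm}
\usepackage{braket}
\usepackage{amsthm}
\usepackage{hyperref}

\allowdisplaybreaks[1]

\newcommand{\e}{{\rm e}}
\newcommand{\ii}{{\rm i}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Esq}{E_{\text{sq}}}
\newcommand{\Eppt}{E_{\text{D}}^{\text{PPT}}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Proof of the Half Mutual Information Formula for the Squashed Entanglement of Random States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ and $B$ be subsystems of dimensions $a$ and $b$ that share a Haar-random pure state with an environment of dimension $n$. When each of the three parties holds a fraction of the qubits bounded away from and below one half, we prove that the squashed entanglement between $A$ and $B$ is
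\begin{equation*}
\frac{1}{2}\ln\frac{ab}{n}+o(1),
\end{equation*}
which is half their mutual information up to a vanishing error. We also prove, to leading order, the conjectured holographic formula
\begin{equation*}
\Esq=\frac{1}{2}I(A\!:\!B)
\end{equation*}
for every random tensor network, and we show that a Bures-Hall random state has squashed entanglement of order one. The proofs rest on a lower bound for the conditional mutual information in terms of partial transposes, valid for all states. It implies that squashed entanglement is at least the PPT-distillable entanglement, and it gives the exact squashed entanglement of the antisymmetric state in every even dimension.
\end{abstract}

\maketitle

\section{Introduction and the Results}
Let $A$, $B$, and $C$ be quantum systems of dimensions $a$, $b$, and $n$, and write $m=ab$. A nonzero vector $\Ket{\psi}\in\mathcal{H}_{A}\otimes\mathcal{H}_{B}\otimes\mathcal{H}_{C}$ leaves the pair $AB$ in the mixed state
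\begin{equation}\label{eq:rho}
\rho=\frac{\tr_{C}\Ket{\psi}\Bra{\psi}}{\Braket{\psi|\psi}}.
\end{equation}
Three standard models of a random $\rho$ are studied here. In the Hilbert-Schmidt ensemble, the coefficients of $\Ket{\psi}$ are independent standard complex Gaussians, so that its direction is Haar distributed. In a random tensor network~\cite{HNQTWY}, $\Ket{\psi}$ is obtained by contracting independent Gaussian tensors along the edges of a graph. In the Bures-Hall ensemble, which we take with $n=m$, one has~\cite{OSZ}
\begin{equation}\label{eq:BH}
\rho\propto(I+U)GG^{\dag}(I+U)^{\dag},
\end{equation}
where $U$ is a Haar unitary and $G$ is an independent complex Gaussian matrix, both of size $m\times m$.

The von Neumann entropy $S(AB)=-\tr(\rho\ln\rho)$ of these states is well understood. Its Hilbert-Schmidt average is given by Page's formula~\cite{Page}. The Bures-Hall averages of entropy and purity were conjectured by Sarkar and Kumar~\cite{SK} and proved by Wei~\cite{Wei}. For $n=m$ they read
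\begin{equation}\label{eq:Wei}
\E\left[S(AB)\right]=\psi_{0}\!\left(\frac{m^{2}}{2}+1\right)-\psi_{0}\!\left(m+\frac{1}{2}\right),\qquad
\E\left[\tr\rho^{2}\right]=\frac{5m^{2}+1}{2m(m^{2}+2)},
\end{equation}
with $\psi_{0}$ the digamma function. Higher cumulants are found in Refs.~\cite{HuangWei,WHW}.

These results describe the entanglement of $AB$ with its environment. The entanglement between $A$ and $B$ requires a measure for mixed states. We study the squashed entanglement of Christandl and Winter~\cite{CW},
\begin{equation}\label{eq:Esq}
\Esq(\rho)=\frac{1}{2}\inf_{\sigma}I(A\!:\!B|E),\qquad I(A\!:\!B|E)=S(AE)+S(BE)-S(E)-S(ABE),
\end{equation}
where $\sigma$ runs over the states on $ABE$ with $\tr_{E}\sigma=\rho$, and $E$ has arbitrary finite dimension. It reduces to the entanglement entropy on pure states, is additive, and lies between the distillable entanglement and the entanglement cost~\cite{CW}. It is also monogamous~\cite{KW} and faithful~\cite{BCY}. Its value is seldom known, because a lower bound has to hold for extensions of every dimension. The basic estimates are~\cite{CW}
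\begin{equation}\label{eq:basic}
\max\{S(A),S(B)\}-S(AB)\leq\Esq(\rho)\leq\frac{1}{2}I(A\!:\!B),
\end{equation}
where $I(A\!:\!B)=S(A)+S(B)-S(AB)$. Further lower bounds use the distance to separable states under restricted measurements~\cite{BCY,LW,BT}.

For the Hilbert-Schmidt ensemble, large-dimension results are available for the entanglement of formation~\cite{HLW}, the separability threshold~\cite{ASY}, the negativity~\cite{Aubrun,SLKV}, and recently the relative entropy of entanglement~\cite{MY}. For squashed entanglement, Hayden, Leung, and Winter~\cite{HLW} applied the upper bound in Eq.~(\ref{eq:basic}). That equation settles the problem when one party is much larger than the other two together. Indeed, $\Esq\to0$ if $n\gg ab$, and $\Esq=\ln a+o(1)$ if $b\gg an$. In the remaining regime it leaves a wide gap. For $a=b=n$, for example, the lower bound is $o(1)$ and the upper bound is $\frac{1}{2}\ln n+o(1)$. To our knowledge, not even the leading order was known there.

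A prediction comes from holography. Hayden, Headrick, and Maloney~\cite{HHM} showed that conditioning on a geometric region $E$ cannot decrease the holographic mutual information. This suggests the conjecture~\cite{UZ} that, to leading order,
\begin{equation}\label{eq:conj}
\Esq(\rho)=\frac{1}{2}I(A\!:\!B)
\end{equation}
for holographic states. The difficulty is to exclude all the non-geometric extensions. Our first result proves Eq.~(\ref{eq:conj}) for Haar-random states, with an error that tends to zero.

\begin{theorem}\label{th:HS}
Fix $\eta>0$, and let $abn\to\infty$ subject to
\begin{equation}\label{eq:regime}
\min\left\{\frac{ab}{n},\frac{an}{b},\frac{bn}{a}\right\}\geq(abn)^{\eta}.
\end{equation}
Over the Hilbert-Schmidt ensemble,
\begin{equation}\label{eq:main}
\Esq(\rho)=\frac{1}{2}I(A\!:\!B)+o(1)=\frac{1}{2}\ln\frac{ab}{n}+o(1),
\end{equation}
where the errors tend to zero in probability and in mean.
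\end{theorem}

For a system of qubits, Eq.~(\ref{eq:regime}) says that each party holds at most a fraction $(1-\eta)/2$ of them.

The second result proves Eq.~(\ref{eq:conj}) in the random tensor network model of holography. Fix a finite connected graph whose nodes are three terminals $A$, $B$, $C$ and at least one further vertex. Parallel edges are allowed. Each edge has dimension $D$, and each non-terminal vertex carries a Gaussian tensor. Let $s_{A}$ be the smallest number of edges whose removal separates $A$ from the other terminals, and define $s_{B}$ and $s_{C}$ likewise. The minimal cuts need not be unique.

\begin{theorem}\label{th:RTN}
For every such graph, as $D\to\infty$,
\begin{equation}\label{eq:RTN}
\frac{\Esq(\rho)}{\ln D}\to\frac{s_{A}+s_{B}-s_{C}}{2}
\end{equation}
in probability, and $I(A\!:\!B)/(2\ln D)$ has the same limit.
\end{theorem}

The third result concerns the critical case in which $n$ is comparable to $m$, so that the mutual information stays bounded.

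\begin{theorem}\label{th:BH}
Let $a=b\to\infty$. Over the Bures-Hall ensemble Eq.~(\ref{eq:BH}), there is an absolute constant $c>0$ such that
\begin{equation}\label{eq:BHres}
\mathbb{P}\left(\Esq(\rho)\geq c\right)\to1,\qquad\E\left[\Esq(\rho)\right]\leq\frac{1}{2}\ln2+o(1).
\end{equation}
The first assertion also holds over the Hilbert-Schmidt ensemble with $n/m\to\lambda\in(0,4)$, with $c$ depending on $\lambda$.
\end{theorem}

We do not determine the limiting value in Theorem~\ref{th:BH}, and we make no claim about states of conformal field theories.

All three results come from a deterministic inequality, whose simplest consequences are as follows. Write $Y^{\Gamma}$ for the partial transpose on $B$ and $\|\cdot\|$ for the operator norm. Let $\Eppt$ be the entanglement distillable by the completely PPT-preserving operations of Rains~\cite{Rains}.

\begin{theorem}\label{th:gen}
Every finite-dimensional bipartite state $\rho$ satisfies
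\begin{equation}\label{eq:gen}
\Esq(\rho)\geq\Eppt(\rho)\qquad\text{and}\qquad\Esq(\rho)\geq-\ln\left\|Y^{\Gamma}\right\|,
\end{equation}
where $Y$ is any Hermitian operator with $\|Y\|\leq1$ and $Y\rho=\rho$.
\end{theorem}

Bounds of the second type were known for the entanglement cost, which is larger than $\Esq$. They are due to Montanaro~\cite{Montanaro}, who also applied them to random subspaces, to Wang and Duan~\cite{WD}, and to Lami and Regula~\cite{LR}. The best choice of $Y$ gives the tempered logarithmic negativity of Ref.~\cite{LR}.

As an example, let $P_{\pm}$ project onto the symmetric and antisymmetric subspaces of $\mathbb{C}^{d}\otimes\mathbb{C}^{d}$. The operator $Y=P_{-}+\frac{d-2}{d+2}P_{+}$ (cf. Refs.~\cite{Rains,EVWW}) has a partial transpose with eigenvalues $\pm d/(d+2)$. Christandl, Schuch, and Winter~\cite{CSW} proved the upper bound $\ln\frac{d+2}{d}$ on the squashed entanglement of $P_{-}/\tr P_{-}$ for even $d$. Theorem~\ref{th:gen} therefore gives
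\begin{equation}
\Esq\!\left(\frac{P_{-}}{\tr P_{-}}\right)=\ln\frac{d+2}{d},\qquad d\text{ even}.
\end{equation}
The remainder of the paper contains the proofs of the four theorems.

\section{Squashed Entanglement over Random Ensembles}
\subsection{Interpolation Inequality}\label{sec:int}
We obtain $I(A\!:\!B|E)$ as the derivative of an analytic function at the edge of a strip. This technique was introduced for recovery maps by Wilde~\cite{Wilde}, see also Ref.~\cite{BT}. The new step is to insert an operator $Y$ at a position where its partial transpose controls the function on the opposite edge.

Transposes and complex conjugates refer to a fixed product basis. Powers and logarithms of positive operators are taken on their supports, and identity factors are omitted. We write $\langle Z,Z'\rangle=\tr(Z^{\dag}Z')$.

Let $\Pi$ be the projector onto the support of $\rho$, and let $A'B'$ be a second copy of $AB$. For an operator $H$ on $AB$, let $H_{AB'}$ be the same operator acting on the factors $A$ and $B'$ of $ABA'B'$. Define
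\begin{eqnarray}
\nu(H)&=&\left\|(\Pi\otimes\bar{\Pi})H_{AB'}(\Pi\otimes\bar{\Pi})\right\|,\label{eq:nu}\\
N(Y)&=&\inf\left\{\sqrt{\nu(G_{1}^{\dag}G_{1})\,\nu(G_{2}^{\dag}G_{2})}~:~Y^{\Gamma}=G_{1}^{\dag}G_{2}\right\}.\label{eq:N}
\end{eqnarray}
The choice $G_{1}=I$ shows that
\begin{equation}\label{eq:Nle}
N(Y)\leq\left\|Y^{\Gamma}\right\|.
\end{equation}
Only the vanishing error in Theorem~\ref{th:HS} needs more than Eq.~(\ref{eq:Nle}).

\begin{proposition}\label{pr:int}
Let $\rho$ be a state and $Y$ a Hermitian operator on $AB$.
\begin{enumerate}
\item[(i)] If $\|Y\|\leq1$ and $Y\rho=\rho$, then $\Esq(\rho)\geq-\ln N(Y)$.
\item[(ii)] If $-I/2\leq Y\leq I$, then for every $\theta>0$,
\begin{equation}\label{eq:robust}
\Esq(\rho)\geq-\ln\left(\left(1+\e^{-\theta}\right)N(Y)+\e^{-\theta}\right)-2\theta\big(1-\tr(\rho Y)\big).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
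Fix an extension $\sigma$ of $\rho$. For an operator $M$ on $AB$, consider the entire function
\begin{equation}\label{eq:F}
F_{M}(\zeta)=\tr\left(\sigma^{1-\zeta/2}\,\sigma_{BE}^{\zeta/2}\,\sigma_{E}^{-\zeta/2}\,M\,\sigma_{AE}^{\zeta/2}\right),
\end{equation}
which is bounded on the strip $0\leq\Re\zeta\leq1$. We claim that for real $t$,
\begin{equation}\label{eq:edges}
|F_{M}(\ii t)|\leq\|M\|,\qquad|F_{M}(1+\ii t)|\leq N(M).
\end{equation}
The first bound holds because $\sigma^{1-\ii t/2}$ has trace norm one and the other powers are contractions.

For the second bound, set $\zeta=1+\ii t$ and
\begin{equation}
J=\sigma^{\zeta/2},\qquad J_{E}=\sigma_{E}^{-\zeta/2},\qquad J_{B}=\sigma_{BE}^{\zeta/2}J_{E},\qquad J_{A}=\sigma_{AE}^{\zeta/2},
\end{equation}
so that $F_{M}(\zeta)=\langle J,J_{B}MJ_{A}\rangle$. For operators $K$ on $A$, $L$ on $B$, and $Z$ on $ABE$, let $\Theta(K\otimes L)Z=KZL^{T}$. This extends linearly to a $*$-representation $\Theta$ of the operators on $AB$. Since $K$ commutes with $J_{B}$ and $L$ commutes with $J_{A}$, we have $J_{B}(K\otimes L)J_{A}=KJ_{B}J_{A}L$. By linearity,
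\begin{equation}\label{eq:key}
J_{B}MJ_{A}=\Theta\!\left(M^{\Gamma}\right)(J_{B}J_{A}).
\end{equation}
If $M^{\Gamma}=G_{1}^{\dag}G_{2}$, the Cauchy-Schwarz inequality now gives
\begin{equation}\label{eq:CS}
|F_{M}(\zeta)|^{2}\leq\left\langle J,\Theta(G_{1}^{\dag}G_{1})J\right\rangle\left\langle J_{B}J_{A},\Theta(G_{2}^{\dag}G_{2})(J_{B}J_{A})\right\rangle.
\end{equation}

To bound the two factors, let $\mathcal{R}(O)=\tr_{AB}(O\sigma)$ for $O$ acting on $AB$, and define functionals on $ABA'B'$ by
\begin{equation}
\Omega_{1}(O\otimes O')=\left\langle J,OJO'^{T}\right\rangle,\qquad
\Omega_{2}(O\otimes O')=\left\langle J_{E},\mathcal{R}(O'^{T})J_{E}\mathcal{R}(O)\right\rangle.
\end{equation}
The first is a vector functional of a $*$-representation, so it is positive. The second is the vector functional $P\otimes P'\mapsto\langle J_{E},P'J_{E}P^{T}\rangle$ composed with the maps $O\mapsto\mathcal{R}(O)^{T}$ and $O'\mapsto\mathcal{R}(O'^{T})$. These maps are completely positive, since their Choi matrices are $\sigma^{T}$ and $\sigma$. Hence $\Omega_{2}$ is positive too. As $\Pi J\Pi=J$ and $\mathcal{R}(\Pi)=\mathcal{R}(I)=\sigma_{E}$, both functionals take the value one at $I$ and at $\Pi\otimes\bar{\Pi}$. They are thus states supported on $\Pi\otimes\bar{\Pi}$, and
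\begin{equation}\label{eq:Om}
\Omega_{i}(H_{AB'})\leq\nu(H),\qquad H\geq0,\quad i=1,2.
\end{equation}
By definition, $\langle J,\Theta(H)J\rangle=\Omega_{1}(H_{AB'})$. The commutation relations used for Eq.~(\ref{eq:key}) also give
\begin{eqnarray}
\left\langle J_{B}J_{A},KJ_{B}J_{A}L^{T}\right\rangle&=&\tr\left(J_{B}^{\dag}J_{B}L^{T}KJ_{A}J_{A}^{\dag}\right)=\tr\left(J_{E}^{\dag}\sigma_{BE}L^{T}J_{E}K\sigma_{AE}\right)\nonumber\\
&=&\tr\left(J_{E}^{\dag}\mathcal{R}(L^{T})J_{E}\mathcal{R}(K)\right),
\end{eqnarray}
so that $\langle J_{B}J_{A},\Theta(H)(J_{B}J_{A})\rangle=\Omega_{2}(H_{AB'})$. Inserting Eq.~(\ref{eq:Om}) into Eq.~(\ref{eq:CS}) proves Eq.~(\ref{eq:edges}).

Now let $Y(\zeta)=Y+\chi(\zeta)(I-Y)$ and $F(\zeta)=F_{Y(\zeta)}(\zeta)$, where $\chi=0$ in case (i) and
\begin{equation}
\chi(\zeta)=\frac{\e^{-\theta\zeta}}{2-\e^{-\theta\zeta}}
\end{equation}
in case (ii). In both cases $Y(0)\sigma=\sigma Y(0)=\sigma$. The support projectors of $\sigma_{AE}$, $\sigma_{BE}$, and $\sigma_{E}$ are absorbed by $\sigma$ in the same way. Therefore
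\begin{equation}\label{eq:der}
F(0)=1,\qquad F'(0)=-\frac{1}{2}I(A\!:\!B|E)+\chi'(0)\big(1-\tr(\rho Y)\big).
\end{equation}
In case (ii) we have $\chi'(0)=-2\theta$, $|\chi(1+\ii t)|\leq\e^{-\theta}$, and $|\chi(\ii t)-1/3|=2/3$. For an eigenvalue $u\in[-1/2,1]$ of $Y$, the last identity implies
\begin{equation}
\left|u+(1-u)\chi(\ii t)\right|\leq\frac{1+2u}{3}+\frac{2(1-u)}{3}=1.
\end{equation}
By Eq.~(\ref{eq:edges}), we obtain $|F(\ii t)|\leq1$ and $|F(1+\ii t)|\leq N_{1}$. Here $N_{1}=N(Y)$ in case (i), and $N_{1}=(1+\e^{-\theta})N(Y)+\e^{-\theta}$ in case (ii). Hadamard's three-lines theorem gives $|F(\zeta)|\leq N_{1}^{\zeta}$ for $0\leq\zeta\leq1$, and hence $F'(0)\leq\ln N_{1}$. The proposition follows from Eq.~(\ref{eq:der}), since the extension was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:gen}]
The second inequality follows from Proposition~\ref{pr:int}(i) and Eq.~(\ref{eq:Nle}). For the first, we use a theorem of Rains~\cite{Rains}: the largest fidelity with a maximally entangled state of Schmidt rank $d$ that a completely PPT-preserving operation can reach from $\rho$ is
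\begin{equation}\label{eq:Rains}
\max\left\{\tr(\rho Y)~:~0\leq Y\leq I,~\left\|Y^{\Gamma}\right\|\leq1/d\right\}.
\end{equation}
For $0<r<\Eppt(\rho)$ there are thus operators $0\leq Y_{k}\leq I$ with $\|Y_{k}^{\Gamma}\|\leq\e^{-kr}$ and $\tr(\rho^{\otimes k}Y_{k})\to1$. Additivity and Eq.~(\ref{eq:robust}) with $\theta=kr$ yield $k\Esq(\rho)\geq kr-\ln3-o(k)$. Hence $\Esq(\rho)\geq r$.
\end{proof}

\subsection{Moment Relations}\label{sec:mom}
To apply Proposition~\ref{pr:int}, we need norms of Gaussian tensor networks. The estimates of this subsection are standard~\cite{HNQTWY,DQW}, and we include their short derivation.

Take a finite graph, not necessarily connected, whose nodes are divided into vertices and terminals. Give each edge $e$ a dimension $d_{e}$, and place an independent standard complex Gaussian tensor at each vertex. An edge with both ends at terminals stands for a Kronecker delta. Contracting the tensors and dividing by $\prod_{e}d_{e}^{1/2}$ produces a vector $\Ket{\psi}$ with $\E\Braket{\psi|\psi}=1$ and one tensor factor per terminal. A cut for a terminal $R$ is the set of edges leaving a set of nodes that contains $R$ and no other terminal. Let $\mu_{R}$ be the minimum of $\prod d_{e}$ over these cuts.

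For permutations of $k$ objects, let $\#(\pi)$ count the cycles of $\pi$, and let $\dist(\pi,\pi')=k-\#(\pi^{-1}\pi')$ be the Cayley metric. Suppose that $\pi_{R}$ permutes the $k$ copies of the factor $R$. Wick's formula gives
\begin{equation}\label{eq:Wick}
\E\left[\Bra{\psi}^{\otimes k}\bigotimes_{R}\pi_{R}\Ket{\psi}^{\otimes k}\right]=\sum_{(\pi_{v})}\prod_{e=uv}d_{e}^{-\dist(\pi_{u},\pi_{v})},
\end{equation}
where the sum runs over one permutation for each vertex.

\begin{lemma}\label{le:cut}
Let $\ell_{R}\geq0$ satisfy $\ell_{R}+\ell_{R'}\leq\dist(\pi_{R},\pi_{R'})$ for all distinct terminals. If there are $V$ vertices, then Eq.~(\ref{eq:Wick}) is at most $(k!)^{V}\prod_{R}\mu_{R}^{-\ell_{R}}$.
\end{lemma}

\begin{proof}
Put $f_{R}(\pi)=\max\{0,\ell_{R}-\dist(\pi,\pi_{R})\}$. By the triangle inequality, at most one $f_{R}$ is positive at any permutation, and $\sum_{R}|f_{R}(\pi)-f_{R}(\pi')|\leq\dist(\pi,\pi')$. For $0<t<\ell_{R}$, the set of nodes with $f_{R}(\pi_{v})>t$ contains $R$ and no other terminal. Integration over $t$ gives
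\begin{equation}
\sum_{e=uv}|f_{R}(\pi_{u})-f_{R}(\pi_{v})|\ln d_{e}\geq\ell_{R}\ln\mu_{R}.
\end{equation}
Summing over $R$ bounds each term of Eq.~(\ref{eq:Wick}) by $\prod_{R}\mu_{R}^{-\ell_{R}}$.
\end{proof}

With two terminals, $\psi$ is a matrix and there is a single minimal cut value $\mu$. Taking a $k$-cycle at one terminal and the identity at the other, Lemma~\ref{le:cut} gives $\E\tr(\psi\psi^{\dag})^{k}\leq(k!)^{V}\mu^{1-k}$. Since $k$ is arbitrary, for every $\epsilon>0$ the operator norm obeys
\begin{equation}\label{eq:norm}
\E\|\psi\|\leq C_{V,\epsilon}\,\mu^{-1/2+\epsilon}.
\end{equation}

\subsection{Hilbert-Schmidt Ensemble}\label{sec:HS}
Assume Eq.~(\ref{eq:regime}) and set
\begin{equation}\label{eq:xyz}
x=\sqrt{ab/n},\qquad y=\sqrt{an/b},\qquad z=\sqrt{bn/a},\qquad\Lambda=abn.
\end{equation}
Then $a=xy$, $b=xz$, $n=yz$, and $x,y,z\geq\Lambda^{\eta/2}$. We call a random number or matrix \emph{negligible} if its expected norm is $O(\Lambda^{-\kappa})$ for some $\kappa>0$. We write $Z\simeq Z'$ if $Z-Z'$ is negligible.

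Let $T=(T_{\alpha\beta\gamma})$ have independent complex Gaussian entries of variance $1/(xyz)$, and regard it as an $m\times n$ matrix. Put
\begin{equation}
Q=TT^{\dag},\qquad X=Q^{\Gamma},\qquad\rho=Q/\tr Q.
\end{equation}
A $p\times q$ standard Gaussian matrix with $p\leq q$ satisfies $\E\|GG^{\dag}/q-I\|=O(\sqrt{p/q})$~\cite{AS}. Applied to the three ways of reading $T$ as a matrix, this gives
\begin{equation}\label{eq:flat}
T^{\dag}T/x\simeq I,\qquad Q/x\simeq\Pi,\qquad\tr_{A}Q/y\simeq I,\qquad\tr_{B}Q/z\simeq I.
\end{equation}

The obvious test operator $Y=\Pi$ loses an additive constant, because the spectrum of $X$ fills the interval $[-2,2]$. We avoid this loss by taking $Y^{\Gamma}$ to be a polynomial in $X$ concentrated near $\pm1$. The facts needed are collected in the next proposition. In it, $\langle h\rangle=(2\pi)^{-1}\int_{-2}^{2}h(t)\sqrt{4-t^{2}}\dd t$, and $\Phi$ projects onto the maximally entangled vector of $\mathbb{C}^{n}\otimes\mathbb{C}^{n}$.

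\begin{proposition}\label{pr:poly}
For every fixed even polynomial $h$ and odd polynomial $g$,
\begin{subequations}
\begin{eqnarray}
m^{-1}\tr h(X)&\simeq&\langle h\rangle,\label{eq:pa}\\
x^{-1}g(X)^{\Gamma}&\simeq&\langle tg\rangle\,\Pi,\label{eq:pb}\\
x^{-2}(T\otimes\bar{T})^{\dag}h(X)_{AB'}(T\otimes\bar{T})&\simeq&\langle h\rangle(I-\Phi)+\langle t^{2}h\rangle\Phi.\label{eq:pc}
\end{eqnarray}
\end{subequations}
\end{proposition}

Equation~(\ref{eq:pa}) is the known semicircle law for the partial transpose~\cite{Aubrun,SLKV,DQW}. We derive all three statements from a Wick expansion, following the usual route through decoupling~\cite{Kwapien} and minimal cuts~\cite{AMP}.

A \emph{diagram} $\mathcal{G}$ is a network with a row terminal and a column terminal, in which every vertex carries $T$ or $\bar{T}$. Its edges have colors $A$, $B$, and $C$, and an edge between two vertices joins a $T$ to a $\bar{T}$. Loops without vertices are allowed and contribute their dimension as a factor. The contraction of $\mathcal{G}$ is a matrix $Z(\mathcal{G})$.

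An $AB$-\emph{strand} is obtained by following edges of colors $A$ and $B$ through the vertices, until the path closes or ends at terminals. It has weight $x$. The $AC$-strands and $BC$-strands are defined likewise and have weights $y$ and $z$. By Eq.~(\ref{eq:xyz}), the dimension of an edge is the product of the weights of the two strands that contain it. A strand that is not closed is called a \emph{cap} if both ends are at the same terminal, and \emph{crossing} otherwise. Define
\begin{equation}
w(\mathcal{G})=\prod_{\text{closed strands}}\text{weight}\;\prod_{\text{caps}}\sqrt{\text{weight}}.
\end{equation}

Let $\pi$ be a partial matching of $T$ vertices with $\bar{T}$ vertices. Form $\mathcal{G}_{\pi}$ by deleting each matched pair and joining its loose edges color by color. Wick's expansion reads
\begin{equation}\label{eq:exp}
Z(\mathcal{G})=\sum_{\pi}Z_{\pi},\qquad Z_{\pi}=(xyz)^{-|\pi|}:\!Z(\mathcal{G}_{\pi})\!:,
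\end{equation}
where $|\pi|$ counts the pairs and the colons denote the Wick product. Put $w_{\pi}=(xyz)^{-|\pi|}w(\mathcal{G}_{\pi})$. We call $\pi$ \emph{dominant} if
\begin{enumerate}
\item[(D1)] $w_{\pi}=w(\mathcal{G})$ as monomials in $x,y,z$,
\item[(D2)] no closed strand of $\mathcal{G}_{\pi}$ contains a vertex, and
\item[(D3)] some cut of $\mathcal{G}_{\pi}$ meets each crossing strand once and meets no other strand.
\end{enumerate}
These conditions do not depend on the dimensions.

\begin{lemma}\label{le:dom}
If $\pi$ is not dominant, then $Z_{\pi}/w(\mathcal{G})$ is negligible. If $\pi$ satisfies (D1) and its pairs are contracted one by one in any order, then at each step, and for each of the three types of strands, the two vertices lie on one strand or on two crossing strands.
\end{lemma}

\begin{proof}
Consider the effect of one contraction on the $AB$-strands. There are three cases.

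If both vertices lie on one strand, the arc between them has an odd number of edges, since $T$ and $\bar{T}$ alternate. Its first and last edges then have the same color, so the arc splits off as a closed strand. The exponent of $x$ in $w$ increases by one.

If they lie on two strands of which one is closed, the strands merge and the exponent decreases by one.

If they lie on two open strands, their four ends are paired in a new way. The exponent changes by $-1$, $0$, or $1$, and the value $1$ requires that both strands were crossing.

The same holds for $y$ and $z$. Each contraction also carries a factor $(xyz)^{-1}$, so it multiplies $w_{\pi}$ by a monomial with non-positive integer exponents. This proves the second assertion. It also shows that $w_{\pi}\leq w(\mathcal{G})/\min\{x,y,z\}$ when (D1) fails.

Suppose next that $\mathcal{G}_{\pi}$ has $r\geq1$ vertices. Let $\tilde{Z}$ be its contraction with independent copies $T^{(1)},\dots,T^{(r)}$ at the different vertices, and realize $T$ as $r^{-1/2}\sum_{i}T^{(i)}$. The tensors $\sqrt{r}\,T^{(i)}-T$ are independent of $T$, and the covariance of two different ones is minus that of $T$. Hence
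\begin{equation}
:\!Z(\mathcal{G}_{\pi})\!:\;=r^{r/2}\,\E\left[\tilde{Z}\,\big|\,T\right].
\end{equation}
The matrix $\tilde{Z}$ is a multiple of a network $\psi$ of Sec.~\ref{sec:mom}. The multiple is the product of the loop factors and of $(xyz)^{-r/2}\prod_{e}d_{e}^{1/2}$. Counting ends of edges shows that $\prod_{e}d_{e}$ equals $(xyz)^{r}$ times the product of the weights of the open strands. Jensen's inequality and Eq.~(\ref{eq:norm}) therefore give, for every $\epsilon>0$,
\begin{equation}\label{eq:Zpi}
\E\|Z_{\pi}\|\leq C_{\epsilon}\Lambda^{\epsilon}\,\frac{w_{\pi}}{u_{\pi}}\sqrt{\frac{\phi_{\pi}}{\mu_{\pi}}}.
\end{equation}
Here $u_{\pi}$ is the product of the weights of the closed strands that contain a vertex, $\phi_{\pi}$ is the product of the weights of the crossing strands, and $\mu_{\pi}$ is the minimal cut value. For $r=0$ the same bound follows directly from Eq.~(\ref{eq:norm}).

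Every cut meets every crossing strand, so $\mu_{\pi}/\phi_{\pi}$ is a monomial with non-negative integer exponents. It equals one only under (D3). Thus the failure of any of the three conditions gains a factor $\min\{x,y,z\}^{-1/2}\leq\Lambda^{-\eta/4}$ in Eq.~(\ref{eq:Zpi}). Choosing $\epsilon<\eta/4$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:poly}]
It is enough to treat monomials. We have
\begin{equation}\label{eq:ladder}
(X^{j})_{\alpha_{0}\beta_{0},\alpha_{j}\beta_{j}}=\sum\prod_{i=1}^{j}T_{\alpha_{i-1}\beta_{i}\gamma_{i}}\bar{T}_{\alpha_{i}\beta_{i-1}\gamma_{i}},
\end{equation}
with summation over the repeated indices. Denote the $i$-th pair of vertices by $T_{i},\bar{T}_{i}$ and call it level $i$.

\emph{Proof of Eq.~(\ref{eq:pa}).} For $k\geq1$, the diagram of $\tr X^{2k}$ has two $AB$-strands, one $AC$-strand, and one $BC$-strand, all closed. Thus $w=x^{2}yz=m$. By (D2), a dominant matching is perfect, and by (D1) it contributes $m$. A perfect matching is a permutation $\pi$ of the levels. With $\tau$ the cyclic shift, its contribution is $a^{\#(\pi\tau)}b^{\#(\pi\tau^{-1})}n^{\#(\pi)}(xyz)^{-2k}$, so (D1) becomes
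\begin{equation}
\#(\pi\tau)+\#(\pi)=\#(\pi\tau^{-1})+\#(\pi)=2k+1,\qquad\#(\pi)=k.
\end{equation}
The first two equalities say that the cycles of $\pi$ form a non-crossing partition and follow both cyclic orders~\cite{NS}, so that they have length at most two. The last one then makes $\pi$ a non-crossing pairing. The number of these is the Catalan number $\langle t^{2k}\rangle$.

\emph{Proof of Eq.~(\ref{eq:pb}).} Let $j$ be odd. The matrix $(X^{j})^{\Gamma}$ has row indices $(\alpha_{0},\beta_{j})$ and column indices $(\alpha_{j},\beta_{0})$. Its $AB$-strands are a row cap through $T_{1},\bar{T}_{2},\dots,T_{j}$ and a column cap through $\bar{T}_{1},T_{2},\dots,\bar{T}_{j}$. It has one $AC$-strand, through $T_{1},\bar{T}_{1},T_{2},\bar{T}_{2},\dots$, and one $BC$-strand, through $\bar{T}_{1},T_{1},\bar{T}_{2},T_{2},\dots$. Both are crossing, so $w=x$.

Let $\pi$ be dominant. There are no two crossing strands of the same type, and splitting off closed strands preserves this property. By Lemma~\ref{le:dom}, every contraction therefore acts within one strand of each type, and strands never merge.

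Take any pair of $\pi$ and contract it first. It lies on one cap, so its levels are distinct, say $i<i'$. If the pair is $(T_{i},\bar{T}_{i'})$, all other vertices of the levels $i,\dots,i'$ end up on a closed $AC$-strand. If it is $(\bar{T}_{i},T_{i'})$, they end up on a closed $BC$-strand. They stay on closed strands afterwards, so by (D2) all of them are matched.

It follows that the unmatched vertices form some number $r$ of complete levels. We have $r\geq1$, since each cap has an odd number of vertices. By (D2), these vertices are still on their original caps, so each of the $r$ levels has a $C$ edge joining the two caps. A cut as in (D3) avoids the caps and must contain these $r$ edges. Its value is $yz=n$, which forces $r=1$.

The row cap has one more $T$ than $\bar{T}$, so its surviving vertex is a $T$. Apart from loops, $\mathcal{G}_{\pi}$ is thus the diagram of $Q$, and (D1) gives $Z_{\pi}=Q-\E Q=Q-I/x$. We conclude that $x^{-1}(X^{j})^{\Gamma}\simeq c_{j}\Pi$, where $c_{j}$ is the number of dominant matchings. Finally,
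\begin{equation}
\frac{1}{m}\tr X^{j+1}=\frac{1}{n}\tr\left(\frac{Q}{x}\,\frac{(X^{j})^{\Gamma}}{x}\right)
\end{equation}
tends to $c_{j}$ in probability by Eq.~(\ref{eq:flat}). Hence $c_{j}=\langle t^{j+1}\rangle$ by Eq.~(\ref{eq:pa}).

\emph{Proof of Eq.~(\ref{eq:pc}).} Let $j\geq0$ be even. The matrix $Z=(T\otimes\bar{T})^{\dag}(X^{j})_{AB'}(T\otimes\bar{T})$ has entries
\begin{equation}
Z_{\gamma\gamma',\delta\delta'}=\sum\bar{T}_{\alpha_{0}\beta\gamma}\,T_{\alpha\beta_{0}\gamma'}\,(X^{j})_{\alpha_{0}\beta_{0},\alpha_{j}\beta_{j}}\,T_{\alpha_{j}\beta\delta}\,\bar{T}_{\alpha\beta_{j}\delta'}.
\end{equation}
Its diagram is that of $\tr X^{j+2}$ with the $C$ edges of two adjacent levels cut open. It has two closed $AB$-strands. The $AC$-strands and the $BC$-strands join $\gamma$ to $\delta$ and $\gamma'$ to $\delta'$, so they are crossing and $w=x^{2}$.

Only $C$ edges reach the terminals, so all $AB$-strands of every $\mathcal{G}_{\pi}$ are closed. By (D2), a dominant matching is perfect. What remains is a pair of Kronecker deltas, in which $\gamma$ is joined to $\delta$ or to $\gamma'$. By (D1), the corresponding term is $x^{2}I$ or $x^{2}\Phi$. Thus $x^{-2}Z\simeq c'_{j}(I-\Phi)+c''_{j}\Phi$ for constants $c'_{j}$ and $c''_{j}$. They are identified from
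\begin{equation}
\frac{\tr Z}{x^{2}n^{2}}=\frac{1}{m}\tr\left(X^{j}\left(\frac{\tr_{B}Q}{z}\otimes\frac{\tr_{A}\bar{Q}}{y}\right)\right),\qquad\frac{\tr(Z\Phi)}{x^{2}}=\frac{1}{m}\tr X^{j+2}.
\end{equation}
Since $X^{j}\geq0$, Eqs.~(\ref{eq:flat}) and~(\ref{eq:pa}) give $c'_{j}=\langle t^{j}\rangle$ and $c''_{j}=\langle t^{j+2}\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:HS}]
Fix $\epsilon>0$. Choose a real even polynomial $p$ with
\begin{equation}\label{eq:p}
\langle t^{2}p^{2}\rangle=1,\qquad\langle p^{2}\rangle\leq1+\epsilon,\qquad\langle t^{4}p^{2}\rangle\leq1+\epsilon.
\end{equation}
It is obtained by uniformly approximating on $[-2,2]$ an even continuous function supported close to $\pm1$, and then normalizing.

By Eq.~(\ref{eq:pb}), the Hermitian matrix $Y_{0}=x^{-1}(Xp(X)^{2})^{\Gamma}$ satisfies $Y_{0}\simeq\Pi$. We use this relation, Eq.~(\ref{eq:flat}), and Eq.~(\ref{eq:pc}) for $h=p^{2}$ and $h=t^{2}p^{2}$. By Markov's inequality, there is $\kappa>0$ such that all their errors are at most $\Lambda^{-\kappa}$, outside an event of probability $O(\Lambda^{-\kappa})$. We work outside this event.

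The matrix $Y=Y_{0}/(1+\Lambda^{-\kappa})$ obeys $-I/2\leq Y\leq I$ and $1-\tr(\rho Y)\leq2\Lambda^{-\kappa}$. Since $T(T^{\dag}T)^{-1/2}$ is an isometry onto the range of $\Pi$, Eqs.~(\ref{eq:flat}) and~(\ref{eq:pc}) give
\begin{equation}
\nu\big(h(X)\big)=\max\left\{\langle h\rangle,\langle t^{2}h\rangle\right\}+o(1)\leq1+\epsilon+o(1)
\end{equation}
for both choices of $h$. Take $G_{1}=p(X)$ and $G_{2}=x^{-1}Xp(X)/(1+\Lambda^{-\kappa})$ in Eq.~(\ref{eq:N}). This shows that $N(Y)\leq(1+\epsilon+o(1))/x$. Inserting the bound into Eq.~(\ref{eq:robust}) with $\theta=2\ln x\leq\ln\Lambda$, we find
\begin{equation}
\Esq(\rho)\geq\ln x-\ln(1+\epsilon)-o(1).
\end{equation}
On the other hand, $S(AB)\geq-\ln\|\rho\|=\ln n-o(1)$ by Eq.~(\ref{eq:flat}), so
\begin{equation}
\Esq(\rho)\leq\frac{1}{2}I(A\!:\!B)\leq\ln x+o(1).
\end{equation}
Both quantities lie in $[0,\ln\Lambda]$, so the exceptional event contributes $O(\Lambda^{-\kappa}\ln\Lambda)$ to the mean errors. Letting $\epsilon\to0$ proves Eq.~(\ref{eq:main}).
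\end{proof}

\subsection{Random Tensor Networks}\label{sec:RTN}
Let $\Ket{\psi}$ be the network of Theorem~\ref{th:RTN}, normalized as in Sec.~\ref{sec:mom}, so that $\mu_{R}=D^{s_{R}}$. Write
\begin{equation}
s=\frac{s_{A}+s_{B}-s_{C}}{2},\qquad W=D^{s_{C}}\tr_{C}\Ket{\psi}\Bra{\psi}.
\end{equation}
Cuts for $A$ and $B$ together separate $C$ from both, so $s\geq0$. The rank of $W$ is at most $D^{s_{C}}$, and similarly $S(A)\leq s_{A}\ln D$ and $S(B)\leq s_{B}\ln D$. Since the graph is connected, Eq.~(\ref{eq:Wick}) with $k=2$ gives $\E\Braket{\psi|\psi}^{2}=1+O(1/D)$. Hence $\Braket{\psi|\psi}\to1$ in probability.

\begin{lemma}\label{le:RTN}
There is a constant $K$, depending only on the graph, such that for every fixed $j\geq1$ and $\epsilon>0$, with probability tending to one,
\begin{equation}\label{eq:W}
\|W\|\leq K,\qquad\left\|(W^{j})^{\Gamma}\right\|\leq D^{-s+\epsilon}.
\end{equation}
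\end{lemma}

\begin{proof}
For the first bound, take $k=\lfloor D^{1/V}\rfloor$. The moment $D^{-ks_{C}}\E\tr W^{k}$ is Eq.~(\ref{eq:Wick}) with $\pi_{A}=\pi_{B}=\tau$, a $k$-cycle, and $\pi_{C}=\mathrm{id}$. Therefore
\begin{equation}
\E\tr W^{k}=D^{s_{C}}\sum_{(\pi_{v})}D^{-\Delta},\qquad\Delta=\sum_{e=uv}\dist(\pi_{u},\pi_{v})-(k-1)s_{C}.
\end{equation}
By Menger's theorem, there are $s_{C}$ edge-disjoint paths from $C$ to $\{A,B\}$. The distances along each path add up to at least $k-1$. A vertex $v$ on one of the paths thus satisfies
\begin{equation}
\Delta\geq q(\pi_{v}),\qquad q(\pi)=\dist(\mathrm{id},\pi)+\dist(\pi,\tau)-(k-1).
\end{equation}
For any other vertex $v$, choose a neighbor $v'$ closer to the union of the paths and the terminals. The edge $vv'$ is on none of the paths, so $\Delta\geq\dist(\pi_{v},\pi_{v'})$.

As $D\geq k^{V}$, the term $D^{-\Delta}$ is bounded by a product with one factor $k^{-q(\pi_{v})}$ or $k^{-\dist(\pi_{v},\pi_{v'})}$ for each vertex. We sum over the vertices in order of decreasing distance from that union, using
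\begin{equation}
\sum_{\pi}k^{-\dist(\pi,\pi')}=\prod_{i=0}^{k-1}\left(1+\frac{i}{k}\right)\leq2^{k},\qquad\sum_{\pi}k^{-q(\pi)}=\frac{\E\tr(GG^{\dag})^{k}}{k^{k+1}}\leq C_{0}^{k}.
\end{equation}
Here $G$ is a $k\times k$ standard complex Gaussian matrix, and the absolute constant $C_{0}\geq2$ comes from the Gaussian tail of $\|G\|$~\cite{AS}. We obtain $\E\tr W^{k}\leq D^{s_{C}}C_{0}^{kV}$. With $K=2C_{0}^{V}$, it follows that $\mathbb{P}(\|W\|>K)\leq D^{s_{C}}2^{-k}\to0$.

For the second bound, now let $k$ be fixed. The trace of the $2k$-th power of $(W^{j})^{\Gamma}$ involves $2kj$ copies of $\Ket{\psi}$, labeled by $(i,l)$ with $i$ modulo $2k$ and $1\leq l\leq j$. The permutation $\pi_{C}$ is the identity. Both $\pi_{A}$ and $\pi_{B}$ send $(i,l)$ to $(i,l+1)$ for $l<j$, and they send $(i,j)$ to $(i+1,1)$ and $(i-1,1)$, respectively. Hence
\begin{equation}
\dist(\pi_{A},\pi_{C})=\dist(\pi_{B},\pi_{C})=2kj-1,\qquad\dist(\pi_{A},\pi_{B})=2k-2.
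\end{equation}
Lemma~\ref{le:cut} applies with $\ell_{A}=\ell_{B}=k-1$ and $\ell_{C}=2kj-k$, and yields
\begin{equation}
\E\left\|(W^{j})^{\Gamma}\right\|^{2k}\leq\big((2kj)!\big)^{V}D^{-2ks+s_{A}+s_{B}}.
\end{equation}
Markov's inequality with $2k\epsilon>s_{A}+s_{B}$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:RTN}]
Fix $\epsilon>0$ and an integer $r\geq1$, and set
\begin{equation}
Y=I-(I-W/K)^{r}.
\end{equation}
The following statements hold with probability tending to one. By Lemma~\ref{le:RTN}, $0\leq Y\leq I$. Since $Y$ is a fixed polynomial in $W$ without constant term, the same lemma gives $\|Y^{\Gamma}\|\leq D^{-s+\epsilon}$. The rank bound on $W$ and the inequality $t(1-t/K)^{r}\leq K/r$ on $[0,K]$ imply
\begin{equation}
1-\tr(\rho Y)=\frac{\tr\left(W(I-W/K)^{r}\right)}{D^{s_{C}}\Braket{\psi|\psi}}\leq\frac{2K}{r}.
\end{equation}
Equation~(\ref{eq:robust}) with $\theta=(s+1)\ln D$ then leads to
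\begin{equation}
\Esq(\rho)\geq\left(s-\epsilon-\frac{4K(s+1)}{r}\right)\ln D-\ln3.
\end{equation}
Moreover, $S(AB)\geq-\ln\|\rho\|\geq s_{C}\ln D-\ln(2K)$, so $\Esq(\rho)\leq\frac{1}{2}I(A\!:\!B)\leq s\ln D+O(1)$. Letting $\epsilon\to0$ and $r\to\infty$ proves the theorem.
\end{proof}

\subsection{Bures-Hall Ensemble}\label{sec:BH}
It remains to prove Theorem~\ref{th:BH}, where $m=a^{2}$. The upper bound follows from Eqs.~(\ref{eq:Wei}) and~(\ref{eq:basic}),
\begin{equation}
\E\left[\Esq(\rho)\right]\leq\frac{1}{2}\left(\ln m-\psi_{0}\!\left(\frac{m^{2}}{2}+1\right)+\psi_{0}\!\left(m+\frac{1}{2}\right)\right)\to\frac{1}{2}\ln2.
\end{equation}
For the lower bound, we show that $\Eppt(\rho)$ stays away from zero and apply Theorem~\ref{th:gen}.

In Eq.~(\ref{eq:BH}), the matrices $(I+U)^{\dag}(I+U)$ and $GG^{\dag}/m$ are asymptotically free in probability~\cite{AGZ}. Their first two limiting moments are $2,6$ and $1,2$, and $\|GG^{\dag}/m\|\to4$. Consequently $\|m\rho\|\leq K=9$ with probability tending to one, and
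\begin{equation}\label{eq:purity}
m\tr\rho^{2}\to\frac{6+8-4}{2^{2}}=\frac{5}{2}
\end{equation}
in probability, in agreement with Eq.~(\ref{eq:Wei}). Over the Hilbert-Schmidt ensemble with $n/m\to\lambda$, the bound $\|m\rho\|\leq K$ holds in the same sense with $K$ depending on $\lambda$.

Both ensembles are unitarily invariant. We condition on a spectrum with $\|m\rho\|\leq K$, so that the eigenvectors form a Haar unitary, and now put $X=m\rho^{\Gamma}$. Let $f$ be an $L$-Lipschitz real function. Partial transposition preserves the Hilbert-Schmidt norm, so in this norm $f(X)$ and $f(X)^{\Gamma}$ are $2KL$-Lipschitz functions of the unitary. The mean of $f(X)$ commutes with all product unitaries and is therefore a multiple $f_{0}I$ of the identity.

A $1$-Lipschitz function of an $m\times m$ Haar unitary deviates from its mean by more than $t$ with probability at most $2\e^{-c_{1}mt^{2}}$, where $c_{1}>0$ is absolute~\cite{Meckes}. First, this shows that $m^{-1}\tr f(X)-f_{0}\to0$ in probability. Second, we apply it to the quadratic forms of $f(X)$ and $f(X)^{\Gamma}$ on a $1/4$-net of the unit sphere with at most $9^{2m}$ points. With probability at least $1-\e^{-m}$, we obtain
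\begin{equation}\label{eq:net}
\left\|f(X)-f_{0}I\right\|\leq C_{1}KL,\qquad\left\|f(X)^{\Gamma}-f_{0}I\right\|\leq C_{1}KL,
\end{equation}
with $C_{1}$ absolute. In particular, $f(t)=t$ gives $\|X\|\leq K_{1}=1+C_{1}K$. These estimates are uniform over the spectra considered.

We claim that there are a bounded Lipschitz function $f\geq0$ and a number $\delta>0$, both independent of $m$, such that with probability tending to one,
\begin{equation}\label{eq:neg}
m^{-1}\tr\big(Xf(X)\big)\leq-\delta.
\end{equation}
Over the Hilbert-Schmidt ensemble, Aubrun~\cite{Aubrun} proved that the spectral distribution of $X$ converges in probability to the semicircle law on $[1-2/\sqrt{\lambda},1+2/\sqrt{\lambda}]$. For $\lambda<4$ we may thus take $f(t)=\min\{1,\max\{0,-t\}\}$.

Over the Bures-Hall ensemble, three moments are enough. Let $M=m\rho-I$ and let $\tau$ be a $3$-cycle, so that $\tr(X-I)^{3}=\tr\left(M^{\otimes3}(\tau_{A}\otimes\tau_{B}^{-1})\right)$. By the Weingarten formula~\cite{NS}, $\E M^{\otimes3}$ is a combination of the six permutation operators. Its coefficients are combinations of $(\tr M)^{3}$, $\tr M\tr M^{2}$, and $\tr M^{3}$ with weights $O(m^{-3})$. Since $\tr M=0$ and $\tr M^{3}=O(m)$, they are $O(m^{-2})$. A permutation $\pi$ contributes the trace $a^{\#(\pi\tau)+\#(\pi\tau^{-1})}\leq a^{4}=m^{2}$. Hence $\E\tr(X-I)^{3}=O(1)$.

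Replace $(t-1)^{3}$ by a bounded Lipschitz function that agrees with it on $[-K_{1},K_{1}]$. This changes the mean by an exponentially small amount, since always $\|X\|\leq m$. Concentration then gives $m^{-1}\tr(X-I)^{3}\to0$ in probability. Together with $m^{-1}\tr X=1$ and Eq.~(\ref{eq:purity}), we find
\begin{equation}
\frac{1}{m}\tr\left(X\left(X-\frac{5}{2}I\right)^{2}\right)\to\frac{11}{2}-\frac{25}{2}+\frac{25}{4}=-\frac{3}{4}.
\end{equation}
Thus Eq.~(\ref{eq:neg}) holds with $f(t)=\min\{(t-5/2)^{2},(K_{1}+5/2)^{2}\}$ and $\delta=1/2$.

In either ensemble, Eq.~(\ref{eq:net}) bounds $\|f(X)\|$ and $\|f(X)^{\Gamma}\|$ by a constant $K_{2}$. With probability tending to one, the operator $Y=\frac{1}{2}\left(I-f(X)^{\Gamma}/K_{2}\right)$ then satisfies
\begin{equation}
0\leq Y\leq I,\qquad0\leq Y^{\Gamma}\leq\frac{1}{2}I,\qquad\tr(\rho Y)\geq\frac{1}{2}+\frac{\delta}{2K_{2}}.
\end{equation}
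By Eq.~(\ref{eq:Rains}) with $d=2$, a completely PPT-preserving operation turns $\rho$ into a two-qubit state whose fidelity with a Bell state is at least $1/2+\delta/(2K_{2})$. Local operations and classical communication distill such a state at a rate $c>0$ that depends only on this fidelity bound~\cite{BDSW}. Theorem~\ref{th:gen} now gives $\Esq(\rho)\geq\Eppt(\rho)\geq c$, which completes the proof of Theorem~\ref{th:BH}.

\end{document}
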